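\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Flat free boundaries and homogeneous solutions\\ in the biharmonic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the biharmonic obstacle problem with zero obstacle in dimension $n\ge2$. We prove that a flat free boundary is real analytic, with constants depending only on $n$. Flatness is meant in the purely geometric sense. This removes from Aleksanyan's $C^{1,\alpha}$-regularity theorem the assumption that the non-coincidence set is an NTA domain, as well as the assumptions on the size and the profile of the solution.

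We also find all homogeneous solutions in every dimension; their degrees are $2$, $\frac52$ and $3$. It follows that the free boundary is analytic near every point where the coincidence set has a tangent cone with positive measure and connected complement.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq 2$, be an open set. A nonnegative function $u\in W^{2,2}_{loc}(\Omega)$ is called a \emph{solution} to the biharmonic obstacle problem if, in every ball $B\subset\subset\Omega$, it minimises
\[
J[v]=\int_B(\Delta v)^2dx
\]
among the nonnegative functions in $u+W^{2,2}_0(B)$. Equivalently,
\[
u\ge0,\qquad \Delta^2u\ge0,\qquad u\cdot\Delta^2u=0.
\]
We write $\Omega_u=\{u>0\}$ for the non-coincidence set, $\Lambda_u=\{u=0\}$ for the coincidence set, and $\Gamma_u=\partial\Omega_u\cap\Omega$ for the free boundary.

Frehse \cite{Fr71,Fr73} proved that solutions belong to $W^{3,2}_{loc}\cap C^{1,1}_{loc}$. Caffarelli and Friedman \cite{CF} showed that in the plane they are $C^2$, and that near a point where $\Delta u>0$ the free boundary is contained in a $C^1$-curve. Kinderlehrer, Nirenberg and Spruck \cite{KNS} obtained analyticity in higher order free boundary problems when the solution and the free boundary are already known to be sufficiently smooth.

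The initial regularity of the free boundary in $n$ dimensions was studied by Aleksanyan \cite{A}. She proved that $\Gamma_u$ is a $C^{1,\alpha}$-graph near $0\in\Gamma_u$ under four assumptions:
\begin{enumerate}
\item the derivatives $\nabla'u=(u_1,\dots,u_{n-1})$ are small in $W^{2,2}(B_2)$;
\item $\Omega_u$ is a non-tangentially accessible (NTA) domain;
\item $u=0$ in $B_2\cap\{x_n<-t\}$ for some $t<2$;
\item $\|D^3u\|_{L^2(B_1)}$ is normalised, and $\|D^3u\|_{L^2(B_2)}$ is bounded.
\end{enumerate}
To our knowledge this is still the best available result; see the survey \cite{DH}, and \cite{LN} for the related fourth order Alt--Caffarelli problem. The second assumption is the serious one, since it prescribes the geometry of the unknown set at all points and all scales. The characterisation of blow-ups is listed in \cite{A} as an open question.

Our main result, Theorem \ref{main}, states that there is $\eps=\eps(n)>0$ such that the single condition
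\begin{equation}\label{flat}
u=0\ \text{ in } B_1\cap\{x_n<-\eps\},\qquad u>0\ \text{ in } B_1\cap\{x_n>\eps\}
\end{equation}
implies that $\Gamma_u\cap B_{1/2}$ is a real analytic graph, with estimates depending only on $n$. The four assumptions above imply \eqref{flat} in a smaller ball, by \cite[Lemma 3.4 and Corollary 3.5]{A}. Condition \eqref{flat} concerns one scale only, and involves no norm of $u$.

In Section 2 we recall the known estimates and introduce the functions $H_q=q\Delta u-2\nabla q\cdot\nabla u$, with $q$ affine, which are harmonic in $\Omega_u$.

In Section 3 we show that every solution satisfies
\[
\Delta u\ge\frac{1}{2n}\frac{|\nabla u|^2}{u}-Cu
\]
in the interior. This takes the place of the missing comparison principle. We deduce that $\Omega_u$ always satisfies the interior corkscrew condition, with control on the size of $u$ in the corkscrew ball.

In Section 4 we prove the main theorem. As in \cite{An,A} we linearise and iterate, but the quantity that we improve is $H_q$, which solves a second order equation. An example shows that closeness to $\frac16(x_n)_+^3$ does not by itself give regularity.

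In Section 5 we prove that the nonzero homogeneous solutions of positive degree are, up to a rotation, the nonnegative quadratic forms, the functions $a(x_n)_+^3+b(x_n)_-^3$, and the multiples of the planar solution of degree $\frac52$ found in \cite{A} (Theorem \ref{class}). We use this to prove analyticity at conical points without any flatness assumption (Theorem \ref{cone}).

The full analogue of Caffarelli's theorem \cite{C} would assert regularity at every free boundary point where $\Lambda_u$ has positive density. We do not prove this. We know of no monotonicity formula that makes blow-ups homogeneous, and for this reason Theorem \ref{cone} assumes a tangent cone.

\section{Basic properties of solutions}

The letters $c$ and $C$ denote positive constants that depend only on $n$, unless other arguments are displayed. We write $x=(x',x_n)$ and $B_r^+=B_r\cap\{x_n>0\}$. Subscripts on functions denote derivatives, except when they index a sequence.

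\subsection{Known estimates}

\begin{proposition}[\cite{Fr71,Fr73,CF}, {\cite[Section 2]{A}}]\label{known}
Let $u$ be a solution in $B_1$. Then $u\in W^{3,2}_{loc}\cap C^{1,1}_{loc}$, the distribution $\mu=\Delta^2u$ is a nonnegative measure supported in $\Lambda_u$, and
\[
\|u\|_{W^{3,2}(B_{1/2})}+\|\Delta u\|_{L^\infty(B_{1/2})}+\|u\|_{C^{1,1/2}(B_{1/2})}\le C\|u\|_{L^2(B_1)}.
\]
\end{proposition}

In \cite{A} the right side is the $W^{2,2}$-norm. It can be replaced by the $L^2$-norm through the Caccioppoli inequality, which follows from $\int\Delta u\,\Delta(\zeta^4u)=0$, $\zeta\in C_0^\infty$.

Conversely, let $u\in W^{2,2}_{loc}$ be continuous and nonnegative, and let $\Delta^2u$ be a nonnegative measure supported in $\{u=0\}$. Mollifying a compactly supported $f\in W^{2,2}$ with $f\ge-u$, we find $\int\Delta u\,\Delta f\ge0$. Hence $u$ is a solution. In particular, every locally bounded sequence of solutions has a subsequence that converges to a solution in $C^1_{loc}\cap W^{2,2}_{loc}$.

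\begin{lemma}\label{chain}
Let $v\ge0$ be biharmonic in a connected open set $U$, let $A\subset U$ be compact, and let $B\subset U$ be a ball. Then $\sup_Av\le C(U,A,B)\int_Bv$.
\end{lemma}

\begin{proof}
We have $\fint_{B_r(x)}v=v(x)+\frac{r^2}{2(n+2)}\Delta v(x)$. Since $v(x)\ge0$, it follows that $\int_{B_{3r}(x)}v\le3^{n+2}\int_{B_r(x)}v$ whenever $B_{3r}(x)\subset U$. Apply this along a chain of balls, and use the interior estimate $\sup_{B_r(x)}v\le C\fint_{B_{2r}(x)}v$.
\end{proof}

\subsection{The Laplacian of a solution}

The function $\Delta u$ is subharmonic and locally bounded. Throughout, $w$ denotes its upper semicontinuous representative. Every point is a Lebesgue point of $w$, because the averages of $w$ decrease to its value.

Since $\mu=\Delta w$ with $w\in W^{1,2}_{loc}$, the measure $\mu$ does not charge sets of zero capacity, and
\begin{equation}\label{pair}
\int g\,d\mu=-\int\nabla w\cdot\nabla g\,dx
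\end{equation}
for compactly supported $g\in W^{1,2}$. Sobolev functions are always taken in their precise representatives; see \cite{Z}.

\begin{lemma}\label{sign}
Let $u$ be a solution and $x_0\in\Lambda_u$. Then $w(x_0)\geq0$ and $\liminf_{x\to x_0}w(x)\ge0$. Moreover, $D^2u\ge0$ and $|D^2u|\le w$ hold $\mu$-almost everywhere.
\end{lemma}

\begin{proof}
If $w(x_0)<0$, then $u$ is strictly superharmonic near its minimum point $x_0$, which is impossible. Thus $w_-=\max(-w,0)$ vanishes on $\Lambda_u$. Take $g=\zeta\min(w_-/\delta,1)$ in \eqref{pair}, where $0\le\zeta\in C_0^\infty$. We get $\int\min(w_-/\delta,1)\nabla w\cdot\nabla\zeta\ge0$. Letting $\delta\to0$ shows that $w_-$ is subharmonic in the sense of distributions. Every point is a Lebesgue point of $w_-$, so $w_-$ is upper semicontinuous. This proves the first statement.

The quotients $h^{-2}(u(x+he)+u(x-he)-2u(x))$ are nonnegative on $\Lambda_u$ and converge to $u_{ee}$ in $W^{1,2}_{loc}$. By \eqref{pair}, $u_{ee}\ge0$ $\mu$-a.e. Finally, the Euclidean norm of a nonnegative matrix is at most its trace.
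\end{proof}

For an affine function $q$ we define
\[
H_q=H_q[u]:=q\,w-2\nabla q\cdot\nabla u\in W^{1,2}_{loc}.
\]
Combinations of this kind are classical in the reflection of biharmonic functions \cite{Du}.

\begin{lemma}\label{Hq}
We have $\Delta H_q=q\mu$, and $\int\zeta^2|\nabla H_q|^2\le4\int H_q^2|\nabla\zeta|^2$ for all $\zeta\in C_0^\infty(\Omega)$.
\end{lemma}

\begin{proof}
The equation is a direct computation. Since $H_q=qw$ on $\Lambda_u$, it gives
\[
\int\nabla H_q\cdot\nabla(\zeta^2H_q)=-\int\zeta^2q^2w\,d\mu\le0,
\]
and the inequality follows.
\end{proof}

\section{Interior balls in the non-coincidence set}

In this section $u$ is an arbitrary solution in $B_1$.

\subsection{A pointwise inequality}

Inequalities of the following type are known for smooth positive solutions of fourth order equations; see \cite{FWX,NNP}, and also \cite{JLW}. Lemma \ref{sign} allows us to run the maximum principle in the presence of the obstacle.

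\begin{proposition}\label{LY}
There is a dimensional constant $C_0\ge1$ such that
\[
\frac1{2n}\frac{|\nabla u|^2}{u}\le w+C_0u\qquad\text{in }\Omega_u\cap B_{1/2}.
\]
\end{proposition}

\begin{proof}
Fix $\delta>0$. In $\Omega_u$ put $f=\log(u+\delta)$, $p=\nabla f$ and $z_0=w/(u+\delta)$. Since $w$ is harmonic there,
\begin{equation}\label{fz}
\Delta f=z_0-|p|^2,\qquad \Delta z_0+2p\cdot\nabla z_0=-z_0^2.
\end{equation}
Let $a=\frac1{2n}$ and $P=a|p|^2-z_0$. From \eqref{fz},
\[
\Delta P+2p\cdot\nabla P=2a|D^2f|^2+2a\,p\cdot\nabla z_0+z_0^2 .
\]
Substituting $\nabla z_0=2aD^2f\,p-\nabla P$, we obtain
\[
\Delta P+2(1+a)p\cdot\nabla P=2a|D^2f+a\,p\otimes p|^2-2a^3|p|^4+z_0^2.
\]
The trace of $D^2f+a\,p\otimes p$ is $-P-(1-2a)|p|^2$. As $a\le\frac14$ and $a^2\le\frac1{8n}$, in the set $\{P>0\}$ we have
\begin{equation}\label{Pineq}
\Delta P+2(1+a)p\cdot\nabla P\ge\frac{2a}n\Big(P^2+\frac{|p|^4}4\Big)-2a^3|p|^4\ge\frac a{4n}(P^2+|p|^4).
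\end{equation}

Let $0\le\zeta\in C_0^\infty(B_1)$ be equal to $1$ in $B_{1/2}$. At points of $\Gamma_u$ we have $\nabla u=0$, so $\limsup P\le0$ there by Lemma \ref{sign}. Hence, if the supremum $X$ of $\zeta^2P$ over $\Omega_u$ is positive, it is attained in $\Omega_u$. At such a point $\zeta\nabla P=-2P\nabla\zeta$ and $\zeta^2\Delta P\le CP$. Then \eqref{Pineq} gives
\[
X^2+(\zeta|p|)^4\le CX+C\zeta|p|X,
\]
and so $X\le C_0$. It remains to let $\delta\to0$.
\end{proof}

\subsection{The corkscrew condition}

We now take $\delta=0$ in the notation above, and set
\[
z=z_0+2C_0=\frac wu+2C_0\qquad\text{in }\Omega_u\cap B_{1/2}.
\]
By Proposition \ref{LY}, $z\ge C_0$, $|z_0|\le z$ and $|p|^2\le2nz$. The quantity $z^{-1/2}$ will serve as a substitute for the distance to $\Lambda_u$.

For $\tau>0$ and $\theta=\frac1{8n+2}$ define
\[
F=F_\tau=z\,\chi(f),\qquad \chi(f)=\cosh\big(\theta(f-\log\tau)\big).
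\]
Then $F\ge z$, and $F\to\infty$ at $\Gamma_u$. By \eqref{fz},
\[
\Delta F+2p\cdot\nabla F=-\chi z_0^2+2\chi'p\cdot\nabla z+z\chi'(z_0+|p|^2)+\theta^2F|p|^2.
\]
We have $\chi z_0^2\ge(z-4C_0)F$. Since $\chi\nabla z=\nabla F-z\chi'p$ and $|\chi'|\le\theta\chi$, we also have $\chi'p\cdot\nabla z\le\theta|p||\nabla F|$. The last two terms are together at most $\theta(1+4n)zF=zF/2$. Therefore
\begin{equation}\label{Fineq}
\Delta F\le C\sqrt z\,|\nabla F|+\Big(4C_0-\frac z2\Big)F\qquad\text{in }\Omega_u\cap B_{1/2}.
\end{equation}

The next lemma adapts the nondegeneracy argument of \cite{C}. Put $\beta=2/\theta$.

\begin{lemma}\label{climb}
There is a dimensional constant $r_0\in(0,\frac1{64})$ with the following property. For $x\in\Omega_u\cap B_{1/8}$ and $0<r\le r_0$ there is $y\in\Omega_u\cap B_r(x)$ such that
\[
z(y)\le Cr^{-2},\qquad\Theta^{-1}u(x)\le u(y)\le\Theta u(x),\qquad\text{where }\Theta=\max\big(1,r^2z(x)\big)^\beta.
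\]
\end{lemma}

\begin{proof}
We claim that there is a dimensional constant $L\ge1$ such that, if $x\in\Omega_u\cap B_{1/4}$ and $Z:=z(x)\ge\max(64C_0,16L^2)$, then some $y\in\Omega_u$ satisfies
\begin{equation}\label{step}
|y-x|<LZ^{-1/2},\qquad z(y)=Z/4,\qquad4^{-\beta}\le u(y)/u(x)\le4^\beta.
\end{equation}
Take $\tau=u(x)$, so that $F(x)=Z$. Let $U$ be the component of $\{F<2Z\}\cap B_{LZ^{-1/2}}(x)$ that contains $x$. If $z(y)=Z/4$ for some $y\in U$, then $\chi<8$ at $y$, and \eqref{step} holds.

Otherwise $Z/4<z\le F<2Z$ in $U$. By \eqref{Fineq} and Young's inequality,
\[
\Delta F\le k\frac{|\nabla F|^2}F-\frac{zF}8\qquad\text{in }U,
\]
with a dimensional constant $k\ge1$. Hence $G=(Z/F)^k$ satisfies $\Delta G\ge zG/8\ge2^{-k-5}Z$. The function $G(y)-c_1Z|y-x|^2$, with $c_1=2^{-k-6}/n$, is therefore subharmonic in $U$. It equals $1$ at $x$, and on $\partial U$ it is at most $\max(2^{-k},4^k-c_1L^2)$. For large $L$ this contradicts the maximum principle, and the claim is proved.

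Choose $r_0$ so that $16L^2r_0^{-2}\ge\max(64C_0,16L^2)$. Starting from $x$, apply \eqref{step} as long as the value of $z$ exceeds $16L^2r^{-2}$. The bounds on the lengths of the steps double each time and stay below $r/4$, so the total length is less than $r/2$. The number $j$ of steps satisfies $4^j\le\max(1,r^2z(x))$.
\end{proof}

\begin{lemma}\label{carl}
Let $x_0\in B_{1/16}$ and $0<r\le r_0$, and assume that $u\not\equiv0$ in $B_r(x_0)$. Then there is $y\in\Omega_u\cap B_{3r}(x_0)$ with $z(y)\le Cr^{-2}$ and $\sup_{B_r(x_0)}u\le Cu(y)$.
\end{lemma}

\begin{proof}
Let $x$ maximise $(2r-|x-x_0|)^{2\beta}u(x)$ in $B_{2r}(x_0)$, and put $d=2r-|x-x_0|$. Then $d^{2\beta}u(x)\ge r^{2\beta}\sup_{B_r(x_0)}u$, and $u\le4^\beta u(x)$ in $B_{d/2}(x)$. Proposition \ref{known} gives $z(x)\le Cd^{-2}$. The point $y$ of Lemma \ref{climb} thus satisfies $u(y)\ge c(d/r)^{2\beta}u(x)$.
\end{proof}

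\begin{lemma}\label{ball}
If $y\in\Omega_u\cap B_{1/16}$ and $z(y)\le Z$, then $B_{c(Z)}(y)\subset\Omega_u$.
\end{lemma}

\begin{proof}
For $x\in\Omega_u\cap B_{1/8}$ and $0<s\le r_0$ let
\[
A(x,s)=B_s(x)\cap\Omega_u\cap\{F_{u(x)}<s^{-2}\}.
\]
In this set $u/u(x)$ lies between two positive constants that depend only on $n$ and $s$. Let $V=\min(F_{u(x)},s^{-2})$, extended by $s^{-2}$ to $\Lambda_u$. This function is Lipschitz in $B_{4s}(x)$. By \eqref{Fineq} it is a weak supersolution of $\Delta V+b\cdot\nabla V-4C_0V=0$ for some vector field $b$ with $|b|\le C/s$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\fint_{B_s(x)}V\le CV(x)\le Cz(x)$. Hence
\begin{equation}\label{meas}
|B_s(x)\setminus A(x,s)|\le Cs^2z(x)\,|B_s|.
\end{equation}

Let $s\le r_0$. By Lemma \ref{carl} there is $x\in B_{3s/4}(y)$ with $z(x)\le Cs^{-2}$ and $\sup_{B_{s/4}(y)}u\le Cu(x)$. By \eqref{meas}, for a small dimensional constant $c_2\le\frac14$ the set $A(x,c_2s)\subset B_s(y)$ has measure at least $\frac12c_2^n|B_s|$. Now fix $s=s(Z)$ so small that \eqref{meas} forces $A(y,s)$ to meet this set. Then $u(x)\le C(Z)u(y)$, and so $u\le C(Z)u(y)$ in $B_{s/4}(y)$. By Proposition \ref{known}, $|\nabla u|\le C(Z)u(y)$ in $B_{s/8}(y)$, which proves the lemma.
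\end{proof}

\begin{theorem}\label{cork}
There is a dimensional constant $c_0\in(0,\frac1{16})$ with the following property. Let $u$ be a solution in $B_1$, let $0<\delta\le r_0$, and assume that $u\not\equiv0$ in $B_\delta$. Then there is $y\in B_{1/16}$ such that
\[
B_{c_0}(y)\subset\Omega_u\qquad\text{and}\qquad\delta^{C}\sup_{B_\delta}u\le u(y)\le\delta^{-C}\sup_{B_{3\delta}}u.
\]
\end{theorem}

\begin{proof}
Lemma \ref{carl} gives $x\in B_{3\delta}$ with $z(x)\le C\delta^{-2}$ and $\sup_{B_\delta}u\le Cu(x)$. Apply Lemma \ref{climb} at $x$ with $r=r_0$, and then Lemma \ref{ball}.
\end{proof}

By scaling, any solution in $\Omega$ satisfies the interior corkscrew condition:
\begin{equation}\label{corkscrew}
\begin{gathered}
\text{if }x\in\overline{\Omega_u}\text{ and }B_r(x)\subset\Omega,\\
\text{then }\Omega_u\cap B_r(x)\text{ contains a ball of radius }c_0r.
\end{gathered}
\end{equation}

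\section{Regularity of the free boundary}

\subsection{Flat solutions}

\begin{definition}
Let $\nu$ be a unit vector and $q(x)=\nu\cdot(x-x_0)$. A solution $u$ in $B_r(x_0)$ is \emph{$\eps$-flat in $B_r(x_0)$ in the direction $\nu$} if in this ball $u=0$ where $q<-\eps r$, and $u>0$ where $q>\eps r$. Its \emph{excess} is
\[
E(x_0,r,\nu)=r\,\frac{\|H_q\|_{L^2(B_{r/2}(x_0))}}{\|u\|_{L^2(B_{r/2}(x_0))}}.
\]
If no direction is named, it is $e_n$. We write $E[u]=E(0,1,e_n)$.
\end{definition}

Both notions are invariant under similarities and under multiplication of $u$ by a positive constant. We call $u$ \emph{normalised} if $\|u\|_{L^2(B_{1/2})}=1$. First we describe the solutions with zero excess.

\begin{lemma}\label{exact}
Let $u\not\equiv0$ be a solution in $B_R$ with $H_{x_n}\equiv0$, which vanishes in some ball contained in $\{x_n<0\}$. Then
\[
u=(x_n)_+^3v,\qquad w=(x_n)_+m,\qquad m=6v+2x_nv_n,
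\]
where $v$ is smooth and even in $x_n$. Moreover, $v(x',|Y|)$ is a positive harmonic function of $(x',Y)$ in the ball of radius $R$ in $\R^{n-1}\times\R^5$.
\end{lemma}

\begin{proof}
By Lemma \ref{Hq}, $x_n\mu=0$. So $u$ is analytic in each open half-ball, and it vanishes in the lower one. Then $w$ is harmonic in $B_R^+$ with zero trace on $\{x_n=0\}$. By odd reflection, $w=(x_n)_+m$ with $m$ smooth and even.

Integrating $2u_n=x_nw$ gives $u=(x_n)_+^3v$, where $v(x)=\frac12\int_0^1t^2m(x',tx_n)\,dt$. The same equation now reads $\Delta v+4v_n/x_n=0$, which is Laplace's equation in $\R^{n+4}$. Since $v\ge0$ and $v\not\equiv0$, it is positive.
\end{proof}

Fix $\eps_0=c_0/32$. Theorem \ref{cork} shows that flatness controls the size of a solution.

\begin{lemma}\label{bound}
If $u$ is $\eps_0$-flat in $B_1$, then $\sup_{B_{7/8}}u\le C\|u\|_{L^2(B)}$ for every ball $B=B_{1/16}((x',0))$ with $|x'|\le\frac34$.
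\end{lemma}

\begin{proof}
Let $x\in\Omega_u\cap B_{7/8}$. Theorem \ref{cork}, applied in $B_{1/8}(x)$ with $\delta=r_0$, gives $y\in B_{15/16}$ with $u(x)\le Cu(y)$ and $B_{4\eps_0}(y)\subset\Omega_u$. By flatness $y_n\ge3\eps_0$. Now use Lemma \ref{chain} in $B_1\cap\{x_n>\eps_0\}$.
\end{proof}

\begin{lemma}\label{comp}
Let $u^j$ be normalised solutions that are $\eps_0$-flat in $B_1$.
\begin{enumerate}
\item If $u^j$ is $\eps_j$-flat in $B_1$ with $\eps_j\to0$, then a subsequence converges in $B_{7/8}$ to a solution as in Lemma \ref{exact}. In particular $E[u^j]\to0$.
\item If $E[u^j]\to0$, then a subsequence converges in $B_{1/2}$ to a solution as in Lemma \ref{exact}. For each $\delta>0$, the solution $u^j$ is $\delta$-flat in $B_{1/4}$ when $j$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{bound}, a subsequence converges in $(C^1_{loc}\cap W^{2,2}_{loc})(B_{7/8})$ to a normalised solution $u^0$, which vanishes for $x_n<-\eps_0$.

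1. Here $u^0$ vanishes for $x_n<0$ and is biharmonic for $x_n>0$. Thus $H_{x_n}[u^0]$ is harmonic in $B_{7/8}$ and vanishes in the lower half-ball. So it vanishes identically.

2. Here $H_{x_n}[u^0]=0$ in $B_{1/2}$, and Lemma \ref{exact} applies. Hence $u^j>0$ in $B_{1/4}\cap\{x_n>\delta/4\}$ for large $j$.

Suppose that, along a subsequence, there are points $x^j\in\Omega_{u^j}\cap B_{1/4}$ with $x^j_n<-\delta/4$. The functions $u^j$ tend to zero uniformly in $B_{3/8}\cap\{x_n<0\}$. Apply Theorem \ref{cork} in $B_{1/8}(x^j)$ with the parameter $\min(\delta/2,r_0)$. We obtain points $y^j\in B_{3/8}$ with $B_{4\eps_0}(y^j)\subset\Omega_{u^j}$ and $u^j(y^j)\to0$. But $y^j_n\ge3\eps_0$, and $u^0>0$ in $B_{1/2}^+$. This is a contradiction.
\end{proof}

\subsection{Linearisation}

\begin{proposition}\label{decay}
There are dimensional constants $\rho\in(0,\frac1{16})$, $\eta_0>0$ and $C_1$ with the following property. Let $u$ be $\eps_0$-flat in $B_1$ with $E[u]\le\eta_0$, and let $\xi$ be a unit vector with $\xi_n\ge\frac12$. Then there are $t\in\R$ and a unit vector $\nu$ such that $u$ is $\eps_0$-flat in $B_\rho(t\xi)$ in the direction $\nu$, and
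\[
|t|+|\nu-e_n|\le C_1E[u],\qquad E(t\xi,\rho,\nu)\le\rho^{1/2}E[u].
\]
\end{proposition}

\begin{proof}
If $E[u]=0$, take $t=0$ and $\nu=e_n$, by Lemma \ref{exact}. Consider normalised $\eps_0$-flat solutions $u^j$ with $0<E_j:=E[u^j]\to0$, and unit vectors $\xi^j$ as in the statement. It is enough to prove the conclusion along a subsequence, with $\rho$ and $C_1$ depending only on $n$.

By Lemma \ref{comp} we may assume that $u^j\to u^0=(x_n)_+^3v$. Lemma \ref{bound} and Harnack's inequality in $\R^{n+4}$ show that $c\le v\le C$ in $B_{1/4}$, with dimensional bounds on the derivatives of $v$. In particular $m(0)=6v(0)\ge c$.

The functions $H_{x_n}[u^j]/E_j$ have norm $1$ in $L^2(B_{1/2})$. By Lemma \ref{Hq}, a subsequence converges to a function $h$ weakly in $W^{1,2}(B_{1/4})$ and strongly in $L^2(B_{1/4})$. By part 2 of Lemma \ref{comp}, $h$ is harmonic in $B_{1/4}^+$ and vanishes in the lower half-ball. Thus $h=(x_n)_+g$, where $g$ is even in $x_n$ and $\|g\|_{C^2(B_{1/8})}\le C$.

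Since $g$ and $m$ are even, there is $\ell(x)=a+b\cdot x'$ with $|a|+|b|\le C$ and $|g-\ell m|\le C|x|^2$ in $B_{1/8}$. We have
\[
H_\ell[u^0]=(x_n)_+\big(\ell m-2x_n^2\,b\cdot\nabla'v\big),
\]
and therefore $|h-H_\ell[u^0]|\le C|x|^3$ in $B_{1/8}$.

Put $q^j=x_n-E_j\ell$ and write $q^j=|\nabla q^j|\,\nu^j\cdot(x-t_j\xi^j)$. For large $j$ we have $|t_j|+|\nu^j-e_n|\le C_1E_j$. As $H_q$ is linear in $q$,
\[
H_{q^j}[u^j]/E_j\to h-H_\ell[u^0]\qquad\text{in }L^2(B_{1/4}).
\]
Consequently the excess of $u^j$ satisfies
\[
\lim_{j\to\infty}\frac{E(t_j\xi^j,\rho,\nu^j)}{E_j}=\rho\,\frac{\|h-H_\ell[u^0]\|_{L^2(B_{\rho/2})}}{\|u^0\|_{L^2(B_{\rho/2})}}\le C\rho.
\]
Fix $\rho$ with $C\rho<\rho^{1/2}$. For large $j$, the flatness in $B_\rho(t_j\xi^j)$ follows from part 2 of Lemma \ref{comp}.
\end{proof}

\subsection{$C^{1,1/2}$-regularity of the free boundary}

\begin{proposition}\label{C1}
For every $\eta>0$ there is $\eps>0$ such that, if $u$ is $\eps$-flat in $B_1$, then
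\[
\Omega_u\cap\{|x'|<\tfrac34\}=\{x\in B_1:\ |x'|<\tfrac34,\ x_n>\phi(x')\},\qquad\|\phi\|_{C^{1,1/2}}\le C\eta.
\]
\end{proposition}

\begin{proof}
We may assume that $\eta$ is small. By part 1 of Lemma \ref{comp}, we can choose $\eps$ so that $u$ is $\eps_0$-flat in $B_{1/4}((x',0))$ with excess at most $\eta$, for all $|x'|<\frac34$.

Fix $x'$ and put $r_k=\rho^k/4$ for $k\geq1$, starting from the radius $\frac14$ at $k=0$. Iterate Proposition \ref{decay}, with $\xi$ always the original vertical direction. We obtain points $x^k$ on the vertical line through $(x',0)$ and unit vectors $\nu^k$, such that $u$ is $\eps_0$-flat in $B_{r_k}(x^k)$ in the direction $\nu^k$, with excess at most $\rho^{k/2}\eta$. (In this proof $r_0$ stands for $\frac14$.) These sequences converge to limits $\bar x=(x',\phi(x'))$ and $\nu(x')$, with
\begin{equation}\label{cauchy}
|x^k-\bar x|\le C\eta\rho^{k/2}r_k,\qquad|\nu^k-\nu(x')|\le C\eta\rho^{k/2}.
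\end{equation}
In particular $\nu^k\cdot e_n\ge\frac12$ at every step, as the iteration requires.

By part 2 of Lemma \ref{comp}, $u$ is $\delta_k$-flat in $B_{r_k/4}(x^k)$ in the direction $\nu^k$. Here $\delta_k\to0$, and $\delta_k\le\min(\rho/4,\eps_0/2)$ if $\eta$ is small. Together with \eqref{cauchy} this gives
\[
u(\bar x+se_n)>0=u(\bar x-se_n)\qquad\text{for }\tfrac5{32}r_{k+1}<s<\tfrac7{32}r_k.
\]
These intervals cover $(0,\frac7{128})$, and larger values of $s$ are covered by the $\eps$-flatness in $B_1$. Hence $\Omega_u$ is the epigraph of $\phi$. Since $\delta_k\to0$, the function $\phi$ is differentiable at $x'$, and $\nu(x')$ is the normal to its graph.

Now let $|y'|<\frac34$ and $|y'-x'|\le r_k/16$. Let $y$ be the point above $y'$ with $\nu^k\cdot(y-x^k)=0$, so that $|y-x^k|\le r_k/8$. Then $u$ is $\eps_0$-flat in $B_{r_k/8}(y)$ in the direction $\nu^k$. By Lemma \ref{bound} applied in $B_{r_k}(x^k)$, the excess in this ball is at most $C\rho^{k/2}\eta$. The iteration started from this ball converges to $(y',\phi(y'))$ and to the normal $\nu(y')$. Thus $|\nu(y')-\nu^k|\le C\eta\rho^{k/2}$. With \eqref{cauchy}, we conclude that $|\nu(y')-\nu(x')|\le C\eta|x'-y'|^{1/2}$.
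\end{proof}

\subsection{Analyticity of the free boundary}

We use a partial hodograph transform, as in \cite{KNS}, and Angenent's device \cite{Ang} of introducing a parameter and applying the analytic inverse function theorem.

\begin{theorem}\label{main}
There are constants $\eps>0$ and $C$, depending only on $n$, such that the following holds. Let $u$ be a solution in $B_1$ with
\[
u=0\ \text{ in } B_1\cap\{x_n<-\eps\},\qquad u>0\ \text{ in } B_1\cap\{x_n>\eps\}.
\]
Then $\Omega_u\cap B_{1/2}=B_{1/2}\cap\{x_n>\phi(x')\}$, where $\phi$ is real analytic in $\{|x'|\le\frac12\}$, and
\[
|\phi|\le\eps,\qquad|D^k\phi|\le C^kk!\quad\text{for all }k\ge1.
\]
Moreover, $u|_{\Omega_u}$ is real analytic up to $\Gamma_u\cap B_{1/2}$, and $u\in C^{2,1}(B_{1/2})$.
\end{theorem}

\begin{proof}
\textit{Step 1: Rescaling.} Let $u$ be normalised, and let $\phi$ be given by Proposition \ref{C1}. The function $w\in W^{1,2}_{loc}$ is harmonic above the graph and vanishes below it. By Lemma \ref{bound} and \cite[Corollary 8.36]{GT},
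\[
\|w\|_{C^{1,1/2}(\overline{\Omega_u}\cap B_{5/8})}\le C.
\]
So $w$ is Lipschitz across $\Gamma_u$. Hence $u\in C^2(B_{5/8})$, and $D^2u=0$ on $\Gamma_u$.

These uniform bounds and part 1 of Lemma \ref{comp} have two consequences. First, $H_{x_n}\to0$ uniformly in $B_{9/16}$ as $\eps\to0$. Second, $w_n\ge c$ on $\Gamma_u\cap\{|x'|\le\frac12\}$ for small $\eps$, because in the limit $w_n=6v\ge c$ on $\{x_n=0\}$.

Let $x_0$ be a point of this part of $\Gamma_u$, and let $\delta>0$ be a small dimensional constant to be fixed below. Replace $u$ by $u(x_0+rx)/(r^3w_n(x_0))$. Choosing first $r$ and then $\eps$ small, depending on $\delta$, we get
\[
\|w-x_n\|_{C^{1,1/2}(\overline{\Omega_u}\cap B_4)}+\|H_{x_n}\|_{L^\infty(B_4)}\le\delta.
\]

\textit{Step 2: The hodograph transform.} Use $y=(x',w(x))$ as coordinates in $\overline{\Omega_u}$. Write the inverse map as $x=(y',\psi(y))$, and put $h(y)=H_{x_n}(x)$. Then $\|\psi-y_n\|_{C^{1,1/2}(B_2^+)}\le C\delta$, and the free boundary is the graph of $\psi(\cdot,0)$. The functions $y_1,\dots,y_n$ and $H_{x_n}$ are harmonic in $x$. This gives
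\begin{equation}\label{hodo}
\dv\mathbf b(\nabla\psi)=0,\qquad\sum_{i,j}a^{ij}(\nabla\psi)h_{ij}=0\qquad\text{in }B_2^+,
\end{equation}
where, for $i,j<n$,
\[
\mathbf b(p)=\Big(\frac{p'}{p_n},-\frac{1+|p'|^2}{2p_n^2}\Big),\quad a^{ij}=\delta_{ij},\quad a^{in}=a^{ni}=-\frac{p_i}{p_n},\quad a^{nn}=\frac{1+|p'|^2}{p_n^2}.
\]
Both $D\mathbf b(e_n)$ and $(a^{ij}(e_n))$ equal the identity matrix. As $h=0$ on $\{y_n=0\}$, the boundary Schauder theory gives $\|h\|_{C^{2,1/2}(B_1^+)}\le C\delta$. Further, $h/y_n=x_n-2u_n/w$, and $u_n/w\to0$ at $\Gamma_u$. Thus
\begin{equation}\label{bc}
h=0,\qquad h_n=\psi\qquad\text{on }\{y_n=0\}.
\end{equation}

\textit{Step 3: The parameter.} Fix a smooth domain $D$ with $B_{1/2}^+\subset D\subset B_1^+$, and a radial function $\zeta\in C_0^\infty(B_{1/2})$ with $\zeta(0)=1$. For small $t\in\R^{n-1}$, the map $\Xi_t(y)=y+\zeta(y)(t,0)$ is a diffeomorphism of $\overline D$. Put $\psi^t=\psi\circ\Xi_t$, $h^t=h\circ\Xi_t$, $M=(D\Xi_t)^{-1}$ and $\nabla^t=M^T\nabla$. By \eqref{hodo}, the pair $(\Psi,G)=(\psi^t,h^t)$ annihilates the first two components of
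\begin{align*}
\mathcal F(t,\Psi,G)=\Big(&\Delta_D^{-1}\dv\big(\det(D\Xi_t)\,M\,\mathbf b(\nabla^t\Psi)\big),\ \sum_{i,j}a^{ij}(\nabla^t\Psi)\nabla^t_i\nabla^t_jG,\\
&G|_{\partial D},\ (\Psi-G_n)|_{\partial D}\Big).
\end{align*}
Here $\Delta_D^{-1}$ is the inverse of the Dirichlet Laplacian. The last two components of $\mathcal F(t,\psi^t,h^t)$ do not depend on $t$. Indeed, on $\partial D\cap B_{1/2}$ they vanish by \eqref{bc}, since $\partial_n\Xi_t=e_n$ there. Near the rest of $\partial D$ the map $\Xi_t$ is the identity.

The coefficients are smooth in $y$ and rational in $(t,\nabla\Psi)$. By \cite[Theorem 8.34]{GT}, the map $\mathcal F$ is therefore analytic near $(0,y_n,0)$, from $\R^{n-1}\times C^{1,1/2}(\overline D)\times C^{2,1/2}(\overline D)$ to
\[
\{f\in C^{1,1/2}(\overline D):f|_{\partial D}=0\}\times C^{0,1/2}(\overline D)\times C^{2,1/2}(\partial D)\times C^{1,1/2}(\partial D).
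\]
At that point its derivative with respect to $(\Psi,G)$ is
\[
(\dot\Psi,\dot G)\mapsto\big(\Delta_D^{-1}\Delta\dot\Psi,\ \Delta\dot G,\ \dot G|_{\partial D},\ (\dot\Psi-\dot G_n)|_{\partial D}\big).
\]
This is an isomorphism: one solves a Dirichlet problem for $\dot G$, and then one for $\dot\Psi$. Hence $(t,\Psi,G)\mapsto(t,\mathcal F)$ is an analytic diffeomorphism in a neighbourhood of $(0,y_n,0)$ that depends only on $n$. Its inverse extends to a bounded holomorphic map in a fixed complex neighbourhood.

If $\delta$ and $|t|$ are small, then $(t,\psi^t,h^t)$ lies in the first neighbourhood. Since $\mathcal F(t,\psi^t,h^t)$ is constant, the map $t\mapsto\psi^t$ is analytic with dimensional bounds. So is $t\mapsto\psi^t(0)=\psi(t,0)$. This proves the assertions about $\phi$.

Finally, $w$ and then $u$ solve Dirichlet problems for the Laplacian with analytic data, so they are analytic up to $\Gamma_u$ by \cite{MN}. Since $u\in C^2$, it follows that $u\in C^{2,1}$.
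\end{proof}

The linear estimate of \cite[Theorem 3.13]{A} now holds in every $C^k$-norm. For $i<n$, the function $u_i$ is biharmonic in $\Omega_u$ with $u_i=|\nabla u_i|=0$ on $\Gamma_u$, and $\phi_i=-\Delta u_i/w_n$. The boundary estimates of \cite{ADN} therefore give
\[
\|\nabla\phi\|_{C^k(\{|x'|\le1/4\})}\le C(k)\,\|\nabla'u\|_{L^2(B_{1/2})}\big/\|u\|_{L^2(B_{1/2})}.
\]
For solutions close to the one-dimensional one, the NTA assumption can be replaced by a bound on the measure of a single set.

\begin{corollary}\label{dens}
There is $\eps=\eps(n)>0$ such that, if $u$ is a solution in $B_1$ with
\[
\|u-\tfrac16(x_n)_+^3\|_{L^2(B_1)}\le\eps\qquad\text{and}\qquad|\Lambda_u|\ge(\tfrac12-\eps)|B_1|,
\]
then $\Gamma_u\cap B_{1/4}$ is a real analytic graph.
\end{corollary}

\begin{proof}
As $\eps\to0$, the solution converges locally uniformly to $\frac16(x_n)_+^3$. So it is eventually positive on any compact subset of $B_1^+$, and then $|\Omega_u\cap\{x_n<0\}|\to0$. By \eqref{corkscrew}, for each $\delta>0$ it eventually vanishes in $B_{1/2}\cap\{x_n<-\delta\}$. Apply Theorem \ref{main} in $B_{1/2}$.
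\end{proof}

\subsection{Closeness to the one-dimensional solution is not enough}

\begin{example}
Let $B_R(x_0)\subset\{x_n<0\}$ be a ball tangent to $\{x_n=0\}$, let $P\in\partial B_R(x_0)$, and let $\delta>0$. Then
\[
u=\tfrac16(x_n)_+^3+\delta\,|x-P|^{-n-2}\big(R^2-|x-x_0|^2\big)_+^3
\]
is a solution in $\R^n\setminus\{P\}$. Its free boundary is the union of a plane and a tangent sphere.
\end{example}

\begin{proof}
With $y=x-P$, the second term equals $\delta|y|^{4-n}g(y/|y|^2)$, where $g(Y)=(2Y\cdot(x_0-P)-1)_+^3$. By the Kelvin identity, its bi-Laplacian is $\delta|y|^{-4-n}(\Delta^2g)(y/|y|^2)$. This is a nonnegative measure on the sphere. Thus $\Delta^2u\ge0$, and $u$ vanishes on the support of $\Delta^2u$.
\end{proof}

Taking $x_0=-2e_n$ and $P=-4e_n$, we get solutions arbitrarily close to $\frac16(x_n)_+^3$ in $C^{2,1}(B_2)$ with a singular free boundary point at the origin. So the hypothesis on $|\Lambda_u|$ in Corollary \ref{dens} cannot be omitted.

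\section{On homogeneous solutions}

\subsection{Classification}

\begin{theorem}\label{class}
Let $u\not\equiv0$ be a solution in $\R^n$, homogeneous of degree $\lambda>0$. Then, after a rotation, one of the following holds.
\begin{enumerate}
\item $\lambda=2$, and $u$ is a nonnegative quadratic form.
\item $\lambda=\frac52$, and $u=a\,r^{5/2}\big(\cos\frac\varphi2-\frac15\cos\frac{5\varphi}2\big)$ with $a>0$. Here $r\geq 0$ and $\varphi\in[-\pi,\pi]$ are polar coordinates in the $(x_1,x_2)$-plane.
\item $\lambda=3$, and $u=a(x_n)_+^3+b(x_n)_-^3$ with $a,b\ge0$.
\end{enumerate}
\end{theorem}

All these functions are solutions; for the second one see \cite[Example 4.2]{A}. In the proof we use derivatives of $u$ as test functions in a second order eigenvalue problem, an idea that goes back to Payne's work on plates \cite{P}.

\begin{proof}
Since $u\in C^{1,1}_{loc}$, we have $\gamma:=\lambda-2\ge0$. If $\gamma=0$, then $w$ attains its maximum at the origin by upper semicontinuity. So $w$ is constant, and $u$ is a quadratic form.

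Assume that $\gamma>0$. Applying Proposition \ref{LY} in $B_R$ and letting $R\to\infty$, we get $w\ge|\nabla u|^2/(2nu)>0$ in $\Omega_u$.

\textit{Step 1: Identities on the sphere.} In this proof, integrals are taken over $S=\partial B_1$, and $\nabla$ is the full gradient. Put $N=n+2\gamma$ and
\[
\E_s(f,g)=\int\nabla_Sf\cdot\nabla_Sg-s(s+n-2)\int fg,\qquad\E_s(f)=\E_s(f,f).
\]
If $f$ is smooth and $s$-homogeneous, then $\E_s(f,g)=-\int g\,\Delta f$. The measure $\mu$ is homogeneous, and it induces a nonnegative measure $\sigma$ on $S\cap\Lambda_u$. For $g\in W^{1,2}(S)$ and $a,b\in\R^n$, with $H_b:=H_{b\cdot x}$, we have
\begin{equation}\label{weak}
\begin{gathered}
\E_\gamma(w,g)=-\int g\,d\sigma,\qquad\E_{\gamma+1}(u_a,g)=-\int w_ag,\\
\E_{\gamma+1}(H_b,g)=-\int(b\cdot x)g\,d\sigma.
\end{gathered}
\end{equation}

A smooth $k$-homogeneous vector field $V$ satisfies $\int\dv V=(k+n-1)\int V\cdot x$. We apply this to fields built from a smooth $\lambda$-homogeneous function and its Laplacian. After writing the terms with four derivatives by means of $\E_\gamma$, the resulting identities are continuous in $W^{3,2}(S)$. Hence they hold for $u$. Recall that $u=|\nabla u|=0$ on the support of $\sigma$.

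The fields $u\nabla w$ and $w\nabla u$ give
\[
\int\nabla u\cdot\nabla w=N\gamma\int uw,\qquad\int\nabla u\cdot\nabla w+\int w^2=N(\gamma+2)\int uw.
\]
Hence $\int\nabla u\cdot\nabla w=\frac\gamma2\int w^2$. The field $w\nabla w-D^2u\nabla w$ has divergence $w\Delta w-\sum u_{ij}w_{ij}$, and it gives
\begin{equation}\label{id1}
\begin{aligned}
\sum_{i,j}\E_\gamma(u_{ij})-\E_\gamma(w)&=(N-2)\int\big(\gamma w^2-(\gamma+1)\nabla u\cdot\nabla w\big)\\
&=\frac{N-2}2\,\gamma(1-\gamma)\int w^2.
\end{aligned}
\end{equation}
The field $w_a\nabla u_a-u_a\nabla w_a+(u_a\Delta w)a$ has divergence $w_a^2+u_{aa}\Delta w$. By Lemma \ref{sign}, it gives
\begin{equation}\label{id2}
2(N-2)\int u_aw_a=\int w_a^2+\int u_{aa}\,d\sigma\ge\int w_a^2.
\end{equation}

\textit{Step 2: The case $\gamma\ge1$.} Take $g=u_{ij}^2/(w+\delta)$ in the first equation of \eqref{weak}, and sum over $i$ and $j$. We obtain
\begin{align*}
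\int(w+\delta)^2\Big|\nabla_S\frac{D^2u}{w+\delta}\Big|^2={}&\int|\nabla_SD^2u|^2-\gamma(\gamma+n-2)\int\frac{w\,|D^2u|^2}{w+\delta}\\
&+\int\frac{|D^2u|^2}{w+\delta}\,d\sigma.
\end{align*}
By Lemma \ref{sign}, the last term is at most $\int w\,d\sigma=-\E_\gamma(w)$. Also, $D^2u=0$ almost everywhere in $\Lambda_u$, and $w>0$ in $\Omega_u$. Letting $\delta\to0$ and using \eqref{id1}, we find
\[
\int_{S\cap\Omega_u}w^2\Big|\nabla_S\frac{D^2u}w\Big|^2\le\frac{N-2}2\,\gamma(1-\gamma)\int w^2.
\]
Therefore $\gamma\le1$.

If $\gamma=1$, then in each component $U$ of $\Omega_u$ we have $D^2u=wA$, with a constant symmetric matrix $A$ of trace $1$. The symmetry of $D^3u$ gives $A_{ij}w_k=A_{ik}w_j$, and $\nabla w\ne0$ because $x\cdot\nabla w=w$. So $A=e\otimes e$, and $\nabla w$ is parallel to $e$. Being harmonic, $w$ is then a multiple of $x\cdot e$ in $U$, and $u=\frac16x\cdot D^2u\,x$ is a multiple of $(x\cdot e)^3$. As $u$ vanishes on $\partial U$, the component $U$ is a half-space. This is case 3.

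\textit{Step 3: The case $0<\gamma<1$.} Consider the linear map
\[
T:\R^{2n}\to W^{1,2}(S),\qquad T(a,b)=u_a+H_b.
\]
On the support of $\sigma$ we have $u_a=0$ and $H_b=(b\cdot x)w$. By \eqref{weak} and \eqref{id2},
\begin{equation}\label{neg}
\E_{\gamma+1}(T(a,b))=-\int u_aw_a-\int(b\cdot x)^2w\,d\sigma\le-\frac1{2(N-2)}\int w_a^2.
\end{equation}
Since $\gamma+1<2$, the form $\E_{\gamma+1}$ is positive definite on the orthogonal complement of the affine functions, which has codimension $n+1$. Hence the rank of $T$ is at most $n+1$.

If $T(a,b)=0$, then $w_a=0$ by \eqref{neg}. So $u_a$ is harmonic in $\R^n$ and has non-integer degree. It follows that $u_a=0$, and then $H_b=0$. Thus the spaces $X=\{a:u_a=0\}$ and $Y=\{b:H_b=0\}$ satisfy
\[
\dim X+\dim Y\ge n-1.
\]
The measure $\mu$ is not zero, since $u$ is not a polynomial. By Lemma \ref{Hq} it is supported in $Y^\perp$. Subspaces of codimension two have zero capacity, so $\dim Y\le1$. Moreover $\dim X\le n-2$, because $t^\lambda$ is not biharmonic in one variable. Therefore $\dim X=n-2$ and $\dim Y=1$. Differentiating $(b\cdot x)w=2u_b$ in a direction $a\in X$ shows that $Y\perp X$.

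We may thus assume that $n=2$, that $x_2w=2u_2$, and that $\mu$ is supported in $\{x_2=0\}$. Away from the origin, $u$ is $C^2$ and is smooth up to each side of this line. It vanishes on at least one of the two half-lines. On such a half-line $u_{11}=0$, so $w=u_{22}$. Differentiating $x_2w=2u_2$ gives $w=2u_{22}$ there. Hence $w$ vanishes on each half-line on which $u$ vanishes, and is harmonic elsewhere.

If there were two such half-lines, $\gamma$ would be an integer. So there is only one, say $\varphi=\pm\pi$. Then $\gamma=\frac12$ and $w=6a\,r^{1/2}\cos\frac\varphi2$. The function in case 2 has the same Laplacian. Its difference from $u$ is harmonic in $\R^2$ and has degree $\frac52$, so it is zero.
\end{proof}

\subsection{Free boundary points with a tangent cone}

We call a closed cone $K$ a \emph{tangent cone} to $\Lambda_u$ at $x_0$ if $(\Lambda_u-x_0)/r_j\to K$ locally in the Hausdorff sense, for some sequence $r_j\to0$.

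\begin{theorem}\label{cone}
Let $u$ be a solution, and assume that $\Lambda_u$ has a tangent cone $K$ of positive measure at $x_0\in\Gamma_u$. Then there is a unit vector $e$ such that
\begin{equation}\label{K}
\{x\cdot e=0\}\subset K\subset\{x\cdot e\le0\}.
\end{equation}
If in addition $\R^n\setminus K$ is connected, or $K$ is convex, then $\Gamma_u$ is a real analytic hypersurface near $x_0$.
\end{theorem}

\begin{proof}
Let $x_0=0$. Denote by $\mathcal C$ the set of solutions in $\R^n$ that vanish on $K$ and are biharmonic in $\R^n\setminus K$. It is a convex cone, and it is invariant under dilations. We claim that for $R\ge1$
\begin{equation}\label{doub}
\sup_{B_R}v\le C(R)\int_{B_1}v,
\end{equation}
both for all $v\in\mathcal C$ and for $v=u(r_j\,\cdot)$ with $j\ge j(R)$.

Indeed, suppose that $v\not\equiv0$ in $B_R$. Theorem \ref{cork}, applied in a ball of radius $CR$, gives a point $y$ with $|y|\le CR$, $\sup_{B_R}v\le Cv(y)$ and $B_{cR}(y)\subset\Omega_v$. Hence $\dist(y,K)\ge cR/2$. As $K$ is a cone, the segment from $y$ to $y/(2|y|)$ stays at distance at least $c$ from $K$, after decreasing $c$. So $v$ is biharmonic in a fixed neighbourhood of this segment, and Lemma \ref{chain} gives \eqref{doub}.

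By \eqref{doub} and Proposition \ref{known}, the convex set $\mathcal C_1=\{v\in\mathcal C:\int_{B_1}v=1\}$ is compact for locally uniform convergence. It is not empty, since it contains a limit of multiples of $u(r_j\,\cdot)$. The maps
\[
T_sv=v(s\,\cdot)\Big/\int_{B_1}v(s\,\cdot),\qquad s\ge1,
\]
send $\mathcal C_1$ to itself, are jointly continuous, and satisfy $T_sT_t=T_{st}$. By the Schauder--Tychonoff theorem, $T_s$ has a fixed point $v^k$ for $s=2^{1/k!}$. A limit $v$ of the $v^k$ is fixed by $T_s$ for a dense set of $s\geq1$, and so for all $s\geq1$. Thus $v$ is homogeneous, and its degree is positive because $v(0)=0$.

Since $v$ vanishes on a set of positive measure, Theorem \ref{class} shows that $v=a(x\cdot e)_+^3$. As $v=0$ on $K$ and $\Delta^2v$ is supported in $K$, we obtain \eqref{K}.

Under either additional assumption, \eqref{K} gives $K=\{x\cdot e\le0\}$. Fix $\eps>0$. For large $j$, the function $u(r_j\,\cdot)$ is positive in $B_1\cap\{x\cdot e>\eps\}$. It also vanishes in $B_1\cap\{x\cdot e<-\eps\}$. Otherwise, by \eqref{corkscrew}, it would be positive in a ball of radius $c_0\eps$ contained in $K\cap B_2$, which contradicts the Hausdorff convergence. Now Theorem \ref{main} applies.
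\end{proof}

In particular, the free boundary is analytic wherever the coincidence set is locally a convex set with nonempty interior, or the subgraph of a Lipschitz function that has one-sided derivatives in all directions.

\addcontentsline{toc}{section}{\numberline{}References}
\end{document}
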